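\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\sech}{sech}

\begin{document}
\title{\textbf{Long term dynamics of the Boltzmann--Fermi--Dirac equation at all temperatures}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, for cutoff hard potentials and at every positive temperature, all finite energy solutions of the spatially homogeneous Boltzmann--Fermi--Dirac equation converge to equilibrium exponentially fast, and we identify the optimal rate. For hard spheres this rate obeys Landau's $T^2$ law, with an explicit constant.
\end{abstract}

\section{Introduction}

The kinetic equation for a gas of fermions goes back to Nordheim \cite{No} and to Uehling and Uhlenbeck \cite{UU}. It differs from Boltzmann's equation by factors that block collisions into occupied states. These factors are a small correction in a hot gas, but they dominate in a cold one. Landau's theory of the Fermi liquid predicts that they make the relaxation rate proportional to the square of the temperature, see \cite{AK}.

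For the classical homogeneous Boltzmann equation with cutoff hard potentials, relaxation is well understood. Exponential convergence in $L^1$ was established by Arkeryd \cite{Ar}. Mouhot \cite{Mo} showed that the rate is the spectral gap of the linearized operator, and Lu and Mouhot \cite{LM} extended this to all finite energy data.

Less is known for fermions. The mathematical theory began with Dolbeault \cite{Do}. Lu \cite{Lu} classified the equilibria and proved moment estimates and weak convergence to equilibrium. Lu and Wennberg \cite{LW} obtained strong convergence at high temperature. Twenty years later Liu and Lu \cite{LL} removed this restriction, without obtaining a rate. The first rate for large data, an algebraic one, is due to Borsoni and Lods \cite{BL}. It requires a small quantum parameter, which by scaling is again a high temperature condition. To our knowledge, it has remained open whether large solutions converge exponentially, or at any definite rate, when no such condition holds.

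Our approach follows the analysis of the discrete growth-decay-fragmentation equation by Banasiak, Joel and Shindin \cite{BJS}. They observed that, in a space with a sufficiently high moment, the gain term is controlled by the diagonal loss term. Analyticity and compactness then yield exponential asymptotics. For the linearized Fermi gas the ratio of gain to loss at large velocities is $O(1/m)$, where $m$ is the order of the moment. Hence the order of the moment can take over the role of the small quantum parameter. We show in Theorem~\ref{main} that every solution, apart from the stationary ground states, converges exponentially. The optimal rate is the spectral gap, and the constant depends on the datum only through its mass, momentum and energy. In Theorem~\ref{cold} the same structure, an unbounded diagonal part with a subordinate gain, gives the exact low temperature asymptotics of the rate for hard spheres.

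Several ingredients have earlier sources. The $O(1/m)$ bound is a Povzner inequality, see \cite{Bo}, and \cite{DL} for a recent use of such smallness. The passage from a Gaussian to a polynomial weight is that of \cite{Mo,GMM}. The positivity used in Proposition~\ref{static} was first exploited in \cite{LL}. The limit operator of Section~\ref{ex} and its diagonalization are known in physics \cite{BS,JSW}; what we prove there is that the spectral gap converges to that of this operator.

\section{The model}

The occupation number $f=f(t,v)\in[0,1]$, $v\in\R^3$, satisfies
\begin{equation}\label{bfd}
\partial_tf=Q(f):=\int_{\R^3\times S^2}B\,\Pi(f)\,d\sigma dv_*,\qquad f(0)=f^{in},
\end{equation}
where
\begin{align}
\Pi(f)&=f'f'_*(1-f)(1-f_*)-ff_*(1-f')(1-f'_*)\nonumber\\
&=f'f'_*(1-f-f_*)-ff_*(1-f'-f'_*).\label{Pi}
\end{align}
Here $f_*,f',f'_*$ are the values of $f$ at $v_*$ and at
\[
v'=\tfrac12(v+v_*)+\tfrac12|v-v_*|\sigma,\qquad v'_*=v+v_*-v'.
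\]
The quantum parameter has been scaled to $1$. With $\theta$ the angle between $v-v_*$ and $\sigma$, we assume that
\begin{equation}\label{B}
B=|v-v_*|^\gamma b(\cos\theta),\qquad 0<\gamma\le1,\qquad b\in L^\infty,\quad b>0\ \text{a.e.}
\end{equation}
Symmetrizing, we can take $b$ even. Then the measure $B\,d\sigma dv_*dv$ is invariant under exchanges within the pairs $(v,v_*)$ and $(v',v'_*)$, and under the exchange of the two pairs. Hard spheres correspond to $B=|v-v_*|$, for which this measure is
\begin{equation}\label{Sigma}
d\Sigma=8\,\delta(v+v_*-v'-v'_*)\,\delta(|v|^2+|v_*|^2-|v'|^2-|v'_*|^2)\,dv\,dv_*dv'dv'_*.
\end{equation}
Integrating out the delta functions in another order gives Carleman's formula
\[
|v-v_*|\,d\sigma dv_*=4|v'-v|^{-1}dv'\,dS(v_*),
\]
where $v_*$ runs over the plane through $v'$ orthogonal to $v'-v$.

We put $\la v\ra=(1+|v|^2)^{1/2}$ and denote by $X_s$ the space with the norm
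\[
\|h\|_{[s]}=\int_{\R^3}|h|\la v\ra^sdv.
\]
A \emph{solution} is a function $f\in C([0,\infty);X_0)$ with $0\le f\le1$ and $f(t)\in X_2$ that satisfies \eqref{bfd} in the time-integrated form and conserves mass, momentum and energy. The Fermi--Dirac distributions are
\[
F(v)=\bigl(1+e^{(|v-v_0|^2-\mu)/T}\bigr)^{-1},\qquad T>0,\quad\mu\in\R,\quad v_0\in\R^3.
\]
We use the following results of Lu \cite{Lu}, see also \cite{LW}. Let $0\ne f^{in}\in X_2$ and $0\le f^{in}\le1$.
\begin{enumerate}
\item[(L1)] If $0\ne g\in X_2$, $0\le g\le1$ and $\Pi(g)=0$ a.e., then $g$ is a Fermi--Dirac distribution or the indicator of a ball. Exactly one such $g$ has the mass, momentum and energy of $f^{in}$. It is an indicator only if $f^{in}=g$.
\item[(L2)] A solution exists. For every solution, the entropy
\[
S(f)=-\int\bigl(f\ln f+(1-f)\ln(1-f)\bigr)dv
\]
satisfies
\[
S(f(t))-S(f^{in})=\frac14\int_0^t\!\!\int B\,\Pi(f)\ln\frac{f'f'_*(1-f)(1-f_*)}{ff_*(1-f')(1-f'_*)}\,d\sigma dv_*dv\,d\tau .
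\]
\item[(L3)] For every solution and $s>2$ we have $\sup_{t\ge1}\|f(t)\|_{[s]}\le M_s$, where $M_s$ depends only on $B$, $s$, $\|f^{in}\|_{[0]}$ and $\|f^{in}\|_{[2]}$.
\end{enumerate}

From now on we fix $F$, taking $v_0=0$ by Galilean invariance. Let $\mathcal C_F$ be the set of functions $0\le f\le1$ with the mass, momentum and energy of $F$. By (L1), the sets $\mathcal C_F$ cover all nonzero data except the indicators of balls, which are stationary. Constants may depend on $B$ and $F$.

By concavity, $0\le S\le S(F)$ on $\mathcal C_F$. Also $(x-y)\ln(x/y)\ge(x-y)^2$ on $[0,1]^2$. Thus (L2) gives, for $f^{in}\in\mathcal C_F$,
\begin{equation}\label{diss}
\int_0^\infty\mathcal E(f(t))\,dt\le4S(F),\qquad \mathcal E(f):=\int B\,\Pi(f)^2\,d\sigma dv_*dv.
\end{equation}
Finally, $|v-v_*|\ge|v-v'|$ and the integrals of $F$ over planes are uniformly bounded. Hence Carleman's formula gives
\begin{equation}\label{carl}
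\int BF_*\psi(v')\,d\sigma dv_*\le C\int\psi(u)|u-v|^{\gamma-2}du,\qquad\psi\ge0.
\end{equation}

\section{Analysis of the linear part}

Let
\[
w=F(1-F),\qquad W=FF_*(1-F')(1-F'_*)=(ww_*w'w'_*)^{1/2}.
\]
The linearization of $Q$ at $F$, evaluated at $h=w\phi$, is
\[
Lh=\int BW(\phi'+\phi'_*-\phi-\phi_*)\,d\sigma dv_*=-\nu h+Kh.
\]
Here $\nu=w^{-1}\int BW\,d\sigma dv_*$ and $Kh(u)=\int k(v,u)h(v)dv$, where $k$ is defined by
\begin{equation}\label{k}
\int k(v,u)\psi(u)du=\int B\frac Ww\,(2\psi'-\psi_*)\,d\sigma dv_*.
\end{equation}
The function $w(v)k(v,u)$ is symmetric. Since $\inf(1-F)>0$, we have $cF_*\le W/w\le CF_*$. Therefore
\begin{equation}\label{bounds}
\begin{gathered}
c\la v\ra^\gamma\le\nu(v)\le C\la v\ra^\gamma,\qquad
\int|k(v,u)|\la u\ra^sdu\le C_s\la v\ra^{s+\gamma},\\
|k(v,u)|\le C\bigl(|u-v|^{\gamma-2}+|u-v|^\gamma F(u)\bigr),
\end{gathered}
\end{equation}
where the last bound comes from \eqref{carl}. In particular, $L$ is bounded from $X_{s+\gamma}$ to $X_s$.

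Let $\mathcal N=\operatorname{span}\{1,v_1,v_2,v_3,|v|^2\}$ and, for $\phi\in L^2(\nu w\,dv)$,
\[
\mathcal D(\phi)=\frac14\int BW(\phi'+\phi'_*-\phi-\phi_*)^2\,d\sigma dv_*dv.
\]
The null space of $\mathcal D$ is $\mathcal N$, see \cite[Chapter 3]{CIP}. We define $\nu_0=\operatorname{ess\,inf}\nu>0$ and the spectral gap
\[
\lambda=\inf\Bigl\{\mathcal D(\phi);\ \int w\phi^2dv=1,\ \phi\perp\mathcal N\text{ in }L^2(w\,dv)\Bigr\}.
\]
Let $\mathsf P$ be the orthogonal projection onto $w\mathcal N$ in $H=L^2(w^{-1}dv)$. It extends to a bounded operator on $X_m$ for $m\ge2$, and $\mathsf Ph=0$ means that $h$ has zero mass, momentum and energy. We have $\mathsf PL=L\mathsf P=0$.

We call $\eta>0$ \emph{admissible} if $\eta\le\lambda$ and $\eta<\nu_0$.

\begin{theorem}\label{lin}
\begin{enumerate}
\item Let $0<\varepsilon<1$. For all sufficiently large $m$ we have $K=K_0+K_1$, where $K_0$ has a bounded, compactly supported kernel and
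\begin{equation}\label{rel}
\|K_1h\|_{[m]}\le\varepsilon\|\nu h\|_{[m]}.
\end{equation}
Moreover, $(L,X_{m+\gamma})$ generates an analytic semigroup $(G(t))_{t\ge0}$ on $X_m$.
\item We have $0<\lambda\le\nu_0$. In particular, every $\eta\in(0,\lambda)$ is admissible.
\item If $\eta$ is admissible, then for all sufficiently large $m$
\begin{equation}\label{decay}
\|G(t)h\|_{[m]}\le Ce^{-\eta t}\|h\|_{[m]},\qquad h\in X_m,\quad\mathsf Ph=0.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
ad 1.) Put $E=\la v\ra^2+\la v_*\ra^2$. Then $\la v'\ra^2=E/2+\xi\cdot\sigma$, where $\xi$ does not depend on $\sigma$ and $|\xi|\le E/2$. By convexity, for $m\ge2$,
\[
\int_{S^2}\la v'\ra^md\sigma\le2\pi\Bigl(\frac E2\Bigr)^{m/2}\int_{-1}^1(1+x)^{m/2}dx=\frac{8\pi}{m+2}E^{m/2}.
\]
Inserting this in \eqref{k} and using dominated convergence in $v_*$, we find
\begin{equation}\label{crit}
\limsup_{|v|\to\infty}\frac1{\nu(v)\la v\ra^m}\int|k(v,u)|\la u\ra^mdu\le\frac{C_0}{m+2},
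\end{equation}
with $C_0$ independent of $m$. Let $C_0/(m+2)<\varepsilon$, and choose $R$ so that the quotient in \eqref{crit} is at most $\varepsilon$ for $|v|\ge R$.

For $N\ge R$, let $k_0$ be the restriction of $k$ to the set
\[
\{|v|\le N,\ |u|\le N,\ |u-v|\ge1/N\},
\]
and let $k_1=k-k_0$. By \eqref{bounds}, $k_0$ is bounded, and for $|v|\le R$
\[
\int|k_1|\la u\ra^mdu\le N^{-1}\int|k|\la u\ra^{m+1}du+\int_{|u-v|<1/N}|k|\la u\ra^mdu\le C_{R,m}N^{-1}.
\]
Hence, for large $N$,
\begin{equation}\label{schur}
\int|k_1(v,u)|\la u\ra^mdu\le\varepsilon\nu(v)\la v\ra^m\qquad\text{for all }v,
\end{equation}
which gives \eqref{rel}.

Let $A=-\nu+K_1$ on $X_{m+\gamma}$. For $\operatorname{Re}z\ge0$ we have $|z+\nu|\ge\max\{|z|,\nu\}$, so $\|K_1(z+\nu)^{-1}\|\le\varepsilon$. The Neumann series gives $\|(z-A)^{-1}\|\le((1-\varepsilon)|z|)^{-1}$ for such $z\ne0$. Thus $A$ generates an analytic semigroup, and so does its bounded perturbation $L$, see \cite{EN}. Further,
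\[
\int\operatorname{sgn}(h)\,Ah\,\la v\ra^mdv\le-(1-\varepsilon)\|\nu h\|_{[m]},
\]
whence
\begin{equation}\label{A}
\|e^{tA}\|\le e^{-(1-\varepsilon)\nu_0t}.
\end{equation}

ad 2.) We have
\[
2|\phi(v)\phi(u)|\le\phi(v)^2\frac{\la u\ra^m}{\la v\ra^m}+\phi(u)^2\frac{\la v\ra^m}{\la u\ra^m}.
\]
Since $wk_1$ is symmetric, \eqref{schur} therefore yields
\begin{equation}\label{form}
\Bigl|\mathcal D(\phi)-\int\nu w\phi^2dv+\int\phi\,K_0(w\phi)dv\Bigr|\le\varepsilon\int\nu w\phi^2dv.
\end{equation}
The term containing $K_0$ is weakly sequentially continuous on $L^2(w\,dv)$. In particular, $\mathcal D$ is a closed form on $L^2(\nu w\,dv)$.

Suppose that $\lambda=0$. By \eqref{form}, a minimizing sequence $(\phi_n)$ is bounded in $L^2(\nu w\,dv)$. Each of its weak limit points lies in $\mathcal N\cap\mathcal N^\perp=\{0\}$. Then \eqref{form} gives $\liminf\mathcal D(\phi_n)\ge(1-\varepsilon)\nu_0$, a contradiction.

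Next, take an orthonormal sequence in $\mathcal N^\perp$ supported in a bounded set on which $\nu<\nu_0+\varepsilon$. By \eqref{form}, $\lambda\le(1+\varepsilon)(\nu_0+\varepsilon)$, and $\varepsilon$ is arbitrary.

ad 3.) Choose $\varepsilon$ with $(1-\varepsilon)\nu_0>\eta$. The form $h\mapsto-\mathcal D(h/w)$ defines a self-adjoint operator in $H$. We have $H\subset X_{m+\gamma}$ continuously, and testing with bounded compactly supported functions shows that this operator is a restriction of $L$. Hence its semigroup is the restriction of $G(t)$, and
\[
\|G(t)(I-\mathsf P)\|_{H\to H}\le e^{-\lambda t}.
\]
The operator $K_0$ is bounded from $X_m$ to $H$, and $\mathsf P$ commutes with $G(t)$. If $\mathsf Ph=0$, Duhamel's formula gives
\[
G(t)h=(I-\mathsf P)e^{tA}h+\int_0^tG(t-\tau)(I-\mathsf P)K_0e^{\tau A}h\,d\tau .
\]
Now \eqref{decay} follows from \eqref{A} and $\eta\le\lambda$.
\end{proof}

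\begin{remark}
Estimate \eqref{crit} corresponds to the condition on the moments of the daughter distribution in \cite[Theorem 2]{BJS}. The constant $C_0$ may be large in a cold gas. This only forces a larger $m$, and by (L3) all moments are available.
\end{remark}

\section{The full equation near equilibrium}

We write $f=F+h$ and $Q(f)=Lh+\mathcal R(h)$.

\begin{theorem}\label{loc}
Let $\eta$ be admissible, let $m\ge2$ be such that \eqref{decay} holds, and let $M>0$.
\begin{enumerate}
\item If $f\in\mathcal C_F$ and $\|f\|_{[8m+1]}\le M$, then $\|\mathcal R(h)\|_{[m]}\le C\|h\|_{[m]}^{7/6}$.
\item There are $\delta_0,C>0$ with the following property. If a solution with values in $\mathcal C_F$ satisfies
\[
\sup_{t\ge t_0}\|f(t)\|_{[8m+1]}\le M,\qquad\delta:=\|h(t_0)\|_{[m]}\le\delta_0,
\]
then for all $t\ge0$
\begin{align}
\|h(t_0+t)\|_{[m]}&\le C\delta e^{-\eta t},\label{loc1}\\
\|h(t_0+t)-G(t)h(t_0)\|_{[m]}&\le C\delta^{7/6}e^{-\eta t}.\label{loc2}
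\end{align}
\end{enumerate}
\end{theorem}

\begin{proof}
ad 1.) By \eqref{Pi}, the terms of $\Pi(F+h)$ of degree at least two in $h$ add up to
\begin{multline*}
h'h'_*(1-f-f_*)-hh_*(1-f'-f'_*)\\
+(Fh_*+hF_*)(h'+h'_*)-(F'h'_*+h'F'_*)(h+h_*).
\end{multline*}
The symmetries of the collision measure and \eqref{carl} give
\begin{align*}
\|\mathcal R(h)\|_{[0]}&\le\int B\bigl(2|hh_*|+8|hh'|F_*\bigr)d\sigma dv_*dv\\
&\le C\|h\|_{[1]}^2+C\iint\frac{|h(v)||h(u)|}{|u-v|^{2-\gamma}}\,du\,dv.
\end{align*}
Since $|h|\le1$, splitting at $|u-v|=\|h\|_{[0]}^{1/3}$ bounds the integral in $u$ by $C\|h\|_{[0]}^{(1+\gamma)/3}$. As $\|h\|_{[m]}$ is bounded, we obtain $\|\mathcal R(h)\|_{[0]}\le C\|h\|_{[m]}^{4/3}$.

On the other hand, $|\Pi(f)|\le ff_*+f'f'_*$ and $\la v'\ra\le\la v\ra\la v_*\ra$ give
\begin{equation}\label{Qs}
\|Q(f)\|_{[s]}\le C\|f\|_{[s+1]}^2.
\end{equation}
Together with \eqref{bounds}, this shows that $\|\mathcal R(h)\|_{[8m]}\le C$. The claim follows from H\"older's inequality $\|\cdot\|_{[m]}\le\|\cdot\|_{[0]}^{7/8}\|\cdot\|_{[8m]}^{1/8}$.

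ad 2.) Shift time so that $t_0=0$. By \eqref{Qs}, $h$ is the integral of a bounded function with values in $X_{m+\gamma}=D(L)$. Hence
\[
h(t)=G(t)h(0)+\int_0^tG(t-\tau)\mathcal R(h(\tau))\,d\tau .
\]
The conservation laws give $\mathsf Ph=\mathsf P\mathcal R(h)=0$. The function
\[
y(t)=\sup_{\tau\le t}e^{\eta\tau}\|h(\tau)\|_{[m]}
\]
is continuous. By \eqref{decay} and item 1, the integral term has norm at most $Ce^{-\eta t}y(t)^{7/6}$. Thus $y\le C_1\delta+C_2y^{7/6}$ with $C_1\ge1$, and $y(0)=\delta$. For small $\delta_0$, continuity gives $y\le2C_1\delta$ for all times, and both estimates follow.
\end{proof}

\section{Exponential relaxation}

It remains to show that all solutions reach the neighbourhood in Theorem~\ref{loc} within a common time. For this we use the hard sphere measure \eqref{Sigma}, whatever $B$ is. Let
\[
I(g_1,g_2,g_3,g_4)=\int g_1(v)g_2(v_*)g_3(v')g_4(v'_*)\,d\Sigma .
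\]

\begin{proposition}\label{comp}
If $g\in L^\infty\cap X_2$, then $I(g,g,g,g)\ge0$. The inequality is strict if $g$ is the indicator of a bounded set of positive measure.

Further, let $g_1^n,\dots,g_4^n$ be bounded in $L^\infty$, with either $g_1^n,g_2^n$ or $g_3^n,g_4^n$ bounded in $X_2$. If one of the four sequences is independent of $n$ and another tends to $0$ weakly$^*$ in $L^\infty$, then $I(g_1^n,g_2^n,g_3^n,g_4^n)\to0$.
\end{proposition}

\begin{proof}
We have
\begin{equation}\label{tail}
\int_{|v|^2+|v_*|^2>R^2}|g_1(v)g_2(v_*)|\,d\Sigma\le CR^{-1}\|g_1\|_{[2]}\|g_2\|_{[2]},
\end{equation}
and the same bound holds for the other pair. Since collisions conserve energy, we may therefore assume that all functions are supported in a fixed ball.

Let $\rho_{ij}$ be the density of the image of $g_i(v)g_j(v_*)\,dv\,dv_*$ under the map
\[
(v,v_*)\mapsto(v+v_*,|v|^2+|v_*|^2)\in\R^4 .
\]
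It is bounded and compactly supported. Its Fourier transform is $U_iU_j$, where
\[
U_j(x,\tau)=\int g_j(v)e^{i(x\cdot v+\tau|v|^2)}dv .
\]
By \eqref{Sigma} and Plancherel's theorem,
\[
I(g_1,g_2,g_3,g_4)=8\int_{\R^4}\rho_{12}\rho_{34}=\frac8{(2\pi)^4}\int_{\R^4}U_1U_2\overline{U_3U_4}.
\]
This proves the first assertions. Taking four equal functions also shows that the $U_j^n$ are bounded in $L^4(\R^4)$.

Let $g_i$ be the fixed function and $g_j^n$ the weakly$^*$ null sequence. Then $U_j^n\to0$ pointwise and boundedly. For every ball $Z\subset\R^4$,
\[
|I|\le C\|U_iU_j^n\|_{L^2}\le C\|U_i\|_{L^4(\R^4\setminus Z)}+C\|U_j^n\|_{L^4(Z)}.
\]
We let $n\to\infty$ and then let $Z$ exhaust $\R^4$.
\end{proof}

The next statement is a version of the convergence theorem of \cite{LL} for arbitrary sequences. This form is what gives uniformity in the initial datum.

\begin{proposition}\label{static}
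If $f_n\in\mathcal C_F$ are bounded in $X_3$ and $\mathcal E(f_n)\to0$, then $f_n\to F$ in $X_0$.
\end{proposition}

\begin{proof}
It suffices to find a subsequence converging to $F$. We may assume that $f_n\to g$ weakly$^*$ in $L^\infty$, and the bound in $X_3$ gives $g\in\mathcal C_F$. Put $z_n=f_n-g$.

Since $B>0$ a.e., $\Pi(f_n)\to0$ in $\Sigma$-measure on bounded sets. We have $|\Pi|\le1$ and the tail bound \eqref{tail}, so
\begin{equation}\label{Pi0}
\int|\Pi(f_n)|\,d\Sigma\to0.
\end{equation}
We write $\Pi(f)=f'f'_*(1-f_*)-f\alpha(f)$, where
\[
\alpha(f)=f'f'_*(1-f_*)+f_*(1-f')(1-f'_*)=f'f'_*+f_*(1-f'-f'_*),
\]
and we put $a(v)=\int|v-v_*|\,\alpha(g)\,d\sigma dv_*\ge0$. Note that $ga\in L^1$.

We test $\Pi(f_n)$ with $z_n(v)$. By Proposition~\ref{comp}, $I(z_n,1,f_n,f_n)\to0$. In $I(z_n,f_n,f_n,f_n)$ we substitute $f_n=g+z_n$; every term containing $g$ tends to $0$ by the same proposition. Thus
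\[
I(z_n,1-f_n,f_n,f_n)=-I(z_n,z_n,z_n,z_n)+o(1).
\]
For the other part, with $\psi_n=z_nf_n$,
\[
\int\psi_n\alpha(f_n)\,d\Sigma=I(\psi_n,1,f_n,f_n)+I(\psi_n,f_n,1,1)-2I(\psi_n,f_n,f_n,1).
\]
Each term has the fixed argument $1$. Hence we may replace $f_n$ by $g$ in the last three arguments, one at a time, with an error $o(1)$. The sum is therefore
\[
\int z_nf_na\,dv+o(1)=\int z_n^2a\,dv+o(1).
\]
Now \eqref{Pi0} gives
\[
\int z_n^2a\,dv+I(z_n,z_n,z_n,z_n)\to0.
\]
Both terms are nonnegative, so $\int z_n^2a\,dv\to0$.

We claim that $a>0$ a.e.\ on $\{0<g<1\}$. Otherwise $a$ vanishes on a bounded subset $Y$ of this set with positive measure. But $\alpha(g)>0$ whenever $v_*,v',v'_*\in Y$, so $I(1_Y,1_Y,1_Y,1_Y)=0$. This contradicts Proposition~\ref{comp}.

Hence $z_n\to0$ locally in measure on $\{0<g<1\}$. On each of the sets $\{g=0\}$ and $\{g=1\}$ the functions $z_n$ have a fixed sign, so there weak convergence implies local $L^1$ convergence. By the moment bound, $f_n\to g$ in $X_0$. Along an a.e.\ convergent subsequence, \eqref{Pi0} and Fatou's lemma give $\Pi(g)=0$. By (L1), $g=F$.
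\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
Assume \eqref{B}, and let $F$ be any Fermi--Dirac distribution.
\begin{enumerate}
\item For every $0<\eta<\lambda$ and $s\ge0$ there is $C=C(B,F,\eta,s)$ such that every solution with $f^{in}\in\mathcal C_F$ satisfies
\begin{equation}\label{exp}
\|f(t)-F\|_{[s]}\le Ce^{-\eta t},\qquad t\ge1.
\end{equation}
If $\lambda<\nu_0$, this also holds with $\eta=\lambda$. If $s\le2$, it holds for all $t\ge0$.
\item The statement of item 1 is false for every $\eta>\lambda$, even with $s=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
ad 1.) The rate $\eta$ is admissible. Take $m\ge\max\{s,2\}$ for which \eqref{decay} holds. Let $M=M_{8m+1}$ be given by (L3), and let $\delta_0$ be given by Theorem~\ref{loc}. By Proposition~\ref{static} and interpolation, there is $e_0>0$ such that
\[
f\in\mathcal C_F,\quad\|f\|_{[8m+1]}\le M,\quad\mathcal E(f)\le e_0\quad\Longrightarrow\quad\|f-F\|_{[m]}\le\delta_0.
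\]
By \eqref{diss}, every solution has $\mathcal E(f(t_0))\le e_0$ at some time $t_0\in[1,2+4S(F)/e_0]$. For $t\ge t_0$ we apply \eqref{loc1}. For $1\le t\le t_0$ we use (L3), and for $t\le1$, $s\le2$ we use the conservation laws.

ad 2.) Let $\eta>\lambda$ and choose $0<\vartheta<\lambda$ with $\lambda+19\vartheta<\eta$. There is a bounded $\phi\perp\mathcal N$ with $\int w\phi^2dv=1$ and $\mathcal D(\phi)\le\lambda+\vartheta$. Indeed, bounded compactly supported functions are dense in $L^2(\nu w\,dv)$, and the orthogonality can be restored by adding small multiples of five fixed such functions. The spectral theorem and Jensen's inequality give
\[
\int\phi\,G(t)(w\phi)\,dv\ge e^{-(\lambda+\vartheta)t}.
\]

For $0<\delta\le1/\|\phi\|_\infty$, the datum $f^{in}=F+\delta w\phi$ belongs to $\mathcal C_F$ and satisfies $f^{in}\le2F$. By (L3) and the Appendix, each moment of the solution is bounded on $[0,\infty)$, uniformly in $\delta$. For small $\delta$ we may thus apply \eqref{loc2} with $t_0=0$ and the rate $\lambda-\vartheta$. This gives
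\[
\|\phi\|_\infty\|f(t)-F\|_{[0]}\ge\delta e^{-(\lambda+\vartheta)t}-C\delta^{7/6}e^{-(\lambda-\vartheta)t}.
\]
For a large $t$, choose $\delta=e^{-18\vartheta t}$. The right-hand side is then at least $\frac12e^{-(\lambda+19\vartheta)t}$, which is incompatible with \eqref{exp} as $t\to\infty$.
\end{proof}

\begin{remark}
The constant in \eqref{exp} comes from a compactness argument. We do not claim that it is explicit, or that it stays bounded as $T\to0$.
\end{remark}

\section{Example: hard spheres at low temperature}\label{ex}

For hard spheres the optimal rate in Theorem~\ref{main} can be computed asymptotically.

\begin{theorem}\label{cold}
Let $B=|v-v_*|$ and $\mu>0$. As $T/\mu\to0$,
\[
\frac\lambda{T^2}\to\frac{2\pi^4}7\bigl(\sqrt{217}-5\bigr),\qquad\frac{\nu_0}{T^2}\to4\pi^4 .
\]
In particular, $\lambda<\nu_0$ for small $T/\mu$, and then \eqref{exp} holds with $\eta=\lambda$.
\end{theorem}

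\begin{proof}
Rescaling velocities by $\sqrt\mu$ multiplies rates by $\mu^2$ and $T$ by $\mu$. So we may take $\mu=1$.

\emph{Step 1: separation of variables.} Label $v,v_*,v',v'_*$ by $1,2,3,4$. Write the $i$-th velocity as $r_i\omega_i$, where $|\omega_i|=1$ and $r_i^2=1+Tx_i$, so that $x_1+x_2=x_3+x_4$. With $p(x)=1/(2\cosh(x/2))$ we have $w=p^2$ and $W=p_1p_2p_3p_4$. Let $\underline r=\min_ir_i$, and set $\underline r=0$ if some $x_i\le-1/T$.

Under $d\omega_id\omega_j$, the vector $\xi=r_i\omega_i\pm r_j\omega_j$ has the density $2\pi/(r_ir_j|\xi|)$ on the shell
\[
|\xi|\in J_{ij}:=[\,|r_i-r_j|,\,r_i+r_j\,].
\]
We integrate the product of two such densities in \eqref{Sigma}. This shows that, for given radii, $|v+v_*|$ is uniformly distributed on $J_{12}\cap J_{34}$ and $|v-v'|$ is uniformly distributed on $J_{13}\cap J_{24}$. Since $r_1^2+r_2^2=r_3^2+r_4^2$, the intervals $J_{12}$ and $J_{34}$ are nested, and their intersection has length $2\underline r$. The radial marginal of $d\Sigma$ is therefore
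\[
16\pi^3T^3\,\underline r\,dx_1dx_3dx_4 .
\]
Let $a_{ij}^\ell$ be the mean of the Legendre polynomial $P_\ell(\omega_i\cdot\omega_j)$ for given radii. Then $|a_{ij}^\ell|\le1$.

By rotation invariance, $\mathcal D$ is diagonal in spherical harmonics. Let
\[
\phi=\frac{\psi(x)}{\sqrt r\,p(x)}\,Y(\omega),
\]
where $Y$ is a real harmonic of degree $\ell$, and extend $\psi$ by $0$ to $x\le-1/T$. The Funk--Hecke formula gives
\begin{equation}\label{q}
\frac{\mathcal D(\phi)}{\int w\phi^2dv}=8\pi^2T^2\,\frac{q_{T,\ell}(\psi)}{\|\psi\|^2},\qquad
q_{T,\ell}(\psi)=\int n_T\psi^2dx+\iint\kappa_{T,\ell}(x,y)\psi(x)\psi(y)\,dx\,dy .
\end{equation}
Here $\|\cdot\|$ is the norm of $L^2(\R)$, $\nu=8\pi^2T^2n_T$, and
\begin{align*}
n_T(x_1)&=\iint\frac{\underline r}{r_1}\,\frac{p_2p_3p_4}{p_1}\,dx_3dx_4,\\
\kappa_{T,\ell}(x_1,y)&=\int\frac{\underline r\,a_{12}^\ell}{\sqrt{r_1r_2}}\,p_3p_4\,dx_3\Big|_{x_2=y}
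-2\int\frac{\underline r\,a_{13}^\ell}{\sqrt{r_1r_3}}\,p_2p_4\,dx_4\Big|_{x_3=y}.
\end{align*}
The orthogonality to $\mathcal N$ means that $\psi\perp\sqrt r\,p,\ \sqrt r\,xp$ if $\ell=0$, and that $\psi\perp r^{3/2}p$ if $\ell=1$. It imposes nothing if $\ell\ge2$.

\emph{Step 2: uniform bounds.} Since $\underline r\le\sqrt{r_ir_j}$,
\begin{equation}\label{dom}
|\kappa_{T,\ell}(x,y)|\le(p*p)(x+y)+2(p*p)(x-y).
\end{equation}
So the integral operators in \eqref{q} are bounded on $L^2(\R)$, uniformly in $T$ and $\ell$. The diagonal part, in contrast, is large at infinity:
\begin{equation}\label{large}
n_T(x_1)\ge R^2/128\qquad\text{if }|x_1|\ge R,\quad x_1>-1/T,\quad TR\le1.
\end{equation}
To see this, note that
\[
\frac{p_2p_3p_4}{p_1}=\frac{F_2(1-F_3)(1-F_4)}{1-F_1}=\frac{(1-F_2)F_3F_4}{F_1}.
\]
If $x_1\ge R$, we integrate over $-R/2\le x_2\le0\le x_3\le x_1/2$, a region of area $Rx_1/4$. There the quotient is at least $1/8$, while $\underline r\ge1/2$ and $r_1\le2x_1/R$. If $x_1\le-R$, we integrate over the triangle $x_3,x_4\le0\le x_2$, of area $x_1^2/2$. There the quotient is at least $1/8$ and $\underline r=r_1$. In both cases \eqref{large} follows.

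\emph{Step 3: the limit problem.} We have $\hat p(\zeta)=\pi\sech(\pi\zeta)$, and hence $p*p*p=\frac12(\pi^2+x^2)p$. By dominated convergence,
\[
n_T\to n:=\tfrac12(\pi^2+x^2)\qquad\text{locally uniformly as }T\to0 .
\]
With \eqref{large}, this proves the assertion on $\nu_0$.

For fixed $x_i$, the intervals $J_{12}\cap J_{34}$ and $J_{13}\cap J_{24}$ tend to $[0,2]$. Therefore
\[
a_{13}^\ell\to\int_0^1P_\ell(1-2\tau^2)\,d\tau=\frac1{2\ell+1},\qquad a_{12}^\ell\to\frac{(-1)^\ell}{2\ell+1},
\]
where the integral is evaluated with the generating function of the $P_\ell$. If $T\to0$ and $\ell\to\infty$ simultaneously, both means tend to $0$, because $P_\ell\to0$ locally uniformly on $(-1,1)$. Thus $\kappa_{T,\ell}$ converges pointwise to
\[
\kappa_\ell(x,y)=\frac{(-1)^\ell(p*p)(x+y)-2(p*p)(x-y)}{2\ell+1},
\]
with $\kappa_\infty=0$. Let $q_\ell$ be the form \eqref{q} built from $n$ and $\kappa_\ell$.

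The form $q_\ell$ decouples into even and odd functions. We take the Fourier transform and use the variable $y=\pi\zeta$. On even (upper sign) and odd (lower sign) functions, $q_\ell$ becomes the form of the operator
\[
\frac{\pi^2}2\Bigl(1-\frac{d^2}{dy^2}-\beta(\beta+1)\sech^2y\Bigr),\qquad
\beta(\beta+1)=2\,\frac{2\mp(-1)^\ell}{2\ell+1},\quad\beta\ge0.
\]
The spectrum of the operator in brackets consists of $[1,\infty)$ and the simple eigenvalues $1-(\beta-j)^2$, for integers $0\le j<\beta$. The $j$-th eigenfunction has parity $(-1)^j$, see \cite[\S23]{LaLi}. There are four cases.
\begin{itemize}
\item Even functions, $\ell=0,1$. Here $\beta=1$, and the only eigenvalue is $0$, with $\psi=p$.
\item Odd functions, $\ell=0$. Here $\beta=2$, and the only odd eigenfunction is $\psi=xp$, with eigenvalue $0$.
\item Odd functions, $\ell\ge1$. Here $\beta<1$, and there is no odd eigenfunction.
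\item Even functions, $\ell\ge2$. Here $\beta(\beta+1)\le6/7$, with equality exactly for $\ell=3$. For $\ell=3$ we have $\beta=(\sqrt{217}-7)/14$, so that $1-\beta^2=(\sqrt{217}-5)/14$.
\end{itemize}
Put
\[
\Lambda=\frac{\pi^2}2\cdot\frac{\sqrt{217}-5}{14}<\frac{\pi^2}2 .
\]
Then $q_\ell(\psi)\ge\Lambda\|\psi\|^2$ for all $0\le\ell\le\infty$, provided that $\psi\perp p,\,xp$ when $\ell=0$ and $\psi\perp p$ when $\ell=1$. This bound is attained for $\ell=3$.

\emph{Step 4: convergence of the gap.} For $\psi\in C_c(\R)$ we have $q_{T,3}(\psi)\to q_3(\psi)$. Such functions are dense in the domain of $q_3$, so
\[
\limsup_{T\to0}\frac\lambda{8\pi^2T^2}\le\Lambda .
\]

For the converse, take $T_j\to0$, degrees $\ell_j$ and unit vectors $\psi_j$ that satisfy the orthogonality conditions of Step 1, with
\[
q_{T_j,\ell_j}(\psi_j)\to\Lambda':=\liminf_{T\to0}\frac\lambda{8\pi^2T^2}.
\]
Passing to a subsequence, we have $\ell_j\to\ell\le\infty$ and $\psi_j\to\psi$ weakly. The functions $\sqrt r\,p$, $\sqrt r\,xp$ and $r^{3/2}p$ converge in $L^2(\R)$ to $p$, $xp$ and $p$. Hence $\psi$ satisfies the orthogonality conditions of Step 3.

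By \eqref{dom}, the integrals $\int n_{T_j}\psi_j^2dx$ are bounded. Then \eqref{large} gives
\[
\limsup_j\int_{|x|\ge R}\psi_j^2\,dx\le CR^{-2}.
\]
On $[-R,R]^2$ the kernels converge in the Hilbert--Schmidt norm, by \eqref{dom} and dominated convergence. Consequently the double integral in $q_{T_j,\ell_j}(\psi_j)$ converges to the one in $q_\ell(\psi)$.

For large $R$ and $j$ we have $n_{T_j}\ge\pi^2/2$ outside $[-R,R]$. On $[-R,R]$, the functions $n_{T_j}-\pi^2/2$ converge uniformly to $x^2/2\ge0$. Weak lower semicontinuity, followed by $R\to\infty$, gives
\[
\liminf_j\int n_{T_j}\psi_j^2\,dx\ge\frac{\pi^2}2+\frac12\int x^2\psi^2\,dx .
\]
Therefore
\[
\Lambda'\ge q_\ell(\psi)+\frac{\pi^2}2\bigl(1-\|\psi\|^2\bigr)\ge\Lambda .
\]
Hence $\lambda/T^2\to8\pi^2\Lambda$, which is the stated constant.
\end{proof}

\begin{remark}
If $\gamma=1$ and $0<b_0\le b\le b_1$, the form $\mathcal D$ lies between $b_0$ and $b_1$ times the hard sphere form. So the optimal rate is of order $T^2$ for all such kernels.
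\end{remark}

\section{Appendix: propagation of moments}

In the proof of Theorem~\ref{main}.2 we used the standard bound
\[
\|f(t)\|_{[s]}\le e^{Ct}\|f^{in}\|_{[s]},\qquad s>2,
\]
where $C$ depends only on $B$, $s$ and $\|f^{in}\|_{[2]}$. We include the argument for completeness.

Let $\Phi_n(x)=x^{s/2}$ for $x\le n$, continued along its tangent for $x>n$. The function $\varphi=\Phi_n(\la v\ra^2)$ differs from a multiple of $\la v\ra^2$ by a bounded function. By the conservation laws,
\[
\frac d{dt}\int f\varphi\,dv=\frac12\int Bff_*(1-f')(1-f'_*)(\varphi'+\varphi'_*-\varphi-\varphi_*)\,d\sigma dv_*dv .
\]
By symmetry it suffices to consider $x=\la v\ra^2\ge y=\la v_*\ra^2$. Since $\Phi_n$ is convex and superadditive,
\[
\varphi'+\varphi'_*-\varphi-\varphi_*\le\Phi_n(x+y)-\Phi_n(x)\le y\,\Phi_n'(2x)\le C_s\frac yx\,\Phi_n(x).
\]
Moreover, $B\le Cx$ and the blocking factors lie in $[0,1]$. Hence the derivative is at most $C\|f^{in}\|_{[2]}\int f\varphi\,dv$. Gronwall's lemma and monotone convergence as $n\to\infty$ give the bound.

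\end{document}
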